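\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ALG}{\operatorname{ALG}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\title{A Deterministic $O(\log n)$-Competitive Algorithm for Online\\
Minimum Cost Bipartite Matching with Delays on $n$ Locations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online Minimum cost Bipartite Perfect Matching with Delays (MBPMD), an algorithm pairs requests with servers as they appear in a metric space. It pays for the distances between partners and for the time spent waiting. Azar, Chiplunkar, and Kaplan obtained a randomized $O(\log n)$ ratio on known $n$-point spaces. Kuo recently obtained a deterministic $O(\log m)$ ratio, where $m$ is the number of requests. The latter bound grows with the length of the input even when the locations stay the same. To our knowledge, no deterministic ratio that is independent of $m$ and sublinear in $n$ was known, even on a line.

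We give a deterministic $O(\log n)$-competitive algorithm, where $n$ is the number of distinct locations in the input. It needs no advance knowledge of the metric space, $n$, or $m$, so it implies both bounds above. It uses neither tree embeddings nor augmenting paths. It keeps one robust snapshot of the input at each time scale and matches along the differences of consecutive snapshots.

For the non-bipartite problem we give a second deterministic algorithm, with ratio $O(\log n/\log\log n)$ under the same conditions. This meets the lower bound of Ashlagi et al., which holds for randomized algorithms that know the space.
\end{abstract}

\section{Introduction}

Suppose that a dispatcher runs a fixed set of taxi stands. Passengers and empty taxis keep turning up, and the dispatcher may pair them at once or hold them in the hope of a closer partner. There may be a few hundred stands, while the number of rides grows for as long as the service operates. One would like a guarantee that does not deteriorate with the number of rides.

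This setting is modeled by Minimum cost Bipartite Perfect Matching with Delays (MBPMD)~\cite{ACK,Ash}. There are $m$ requests and $m$ servers, and the cost is the total distance between partners plus the total waiting time. In the non-bipartite problem (MPMD), introduced by Emek, Kutten, and Wattenhofer~\cite{EKW}, there are only requests and any two may be matched. An algorithm is $c$-competitive if its cost $\ALG$ never exceeds $c$ times the offline optimum $\OPT$.

The first results were stated in terms of the number $n$ of points. For MPMD, the ratio in~\cite{EKW} is $O(\log^2 n+\log\Delta)$, where $\Delta$ is the aspect ratio. Azar, Chiplunkar, and Kaplan~\cite{ACK} obtained $O(\log n)$ for both problems; see also~\cite{Ash}. These algorithms are randomized and must know the space, because they start from a random tree embedding. Ashlagi et al.~\cite{Ash} exhibited $n$-point spaces on which every randomized algorithm, against an oblivious adversary, has ratio $\Omega(\log n/\log\log n)$ for MPMD and $\Omega(\sqrt{\log n/\log\log n})$ for MBPMD.

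Deterministic results for general spaces have been stated in terms of $m$. After a series of polynomial bounds~\cite{BKS,BKLS,AJ}, Dufay and Wattenhofer~\cite{DW} reached $O(\log^5 m)$ for MPMD. Ahmadian, Chawla, Kumar, Purohit, and Zhang~\cite{Ahm} reached $O(\log m)$. Kuo~\cite{Kuo} proved an $O(\log m)$ bound for both problems by analyzing the Virtual Robust Matching algorithm. None of these algorithms needs to know the space.

The two logarithmic bounds in $m$ charge the optimum once for each scale between about $\OPT/m$ and $\OPT$. A long input has many such scales even if it uses few locations. As Kuo notes, the deterministic algorithms for trees give only $O(n)$ on a line with $n$ points~\cite{Kuo}. So it has remained open whether the $O(\log n)$ guarantee of~\cite{ACK} requires randomness, and whether it requires knowledge of the space.

\subsection{Our Contribution and Techniques}

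We show that it requires neither. From now on, $n$ is the number of distinct locations that occur in the input. It is at most $2m$ and at most the size of the space.

\begin{theorem}\label{thm:main}
There is a deterministic online algorithm for MBPMD such that, in every metric space and on every input with $n\ge2$ distinct locations,
\[
\ALG\le O(\log n)\cdot\OPT .
\]
The hidden constant is absolute. The algorithm needs no advance knowledge of the metric space, $n$, or $m$.
\end{theorem}

Up to constant factors, Theorem~\ref{thm:main} contains the bipartite upper bounds of both~\cite{ACK} and~\cite{Kuo}. We do not prove a matching lower bound for it. For the non-bipartite problem, our bound in the number of locations is optimal.

\begin{theorem}\label{thm:nb}
There is a deterministic online algorithm for MPMD whose competitive ratio on inputs with $n\ge3$ distinct locations is $O(\log n/\log\log n)$. It needs no advance knowledge of the metric space, $n$, or the number of requests.
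\end{theorem}

By the lower bound of~\cite{Ash}, neither randomization nor knowledge of the space can improve Theorem~\ref{thm:nb} by more than a constant factor.

\paragraph{The snapshot algorithm.}
Let $A(t)$ record, for each location, the number of requests minus the number of servers that have arrived there by time $t$. An optimal solution splits $A(t)$ into a matched part $y^*(t)$ and a waiting part. We treat $A(t)$ as a noisy observation of $y^*(t)$.

For each level $j$, we cut time into windows of length $2^j$ and keep a typical value $Z_j$ of $A$ from the last complete window. Then $A(t)$ is the telescoping sum of the differences $Z_{j-1}-Z_j$. The algorithm applies a minimum-cost flow to the $j$th difference and holds what remains at the points of a $2^j$-net. We call these points \emph{hubs}.

\paragraph{The analysis.}
Each snapshot is close to $y^*$ at the resolution of its level, and the cost of the algorithm is bounded by the sum of these errors. The distance of an optimal pair contributes at $O(\log n)$ levels, because each level ignores very short distances. Waiting is harder to handle, since an item that waits in the optimum is visible at every level. However, waiting near a hub is almost free: consecutive levels hold their contributions at the same hub, where they cancel. We build the nets so that each location changes its hub at most $\log_2 n$ times.

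When a new location appears, we rebuild all the hubs. The cancellation then fails in every window near that moment. There are only $n$ such moments, so these windows cover any interval $O(\log n)$ times on average. This average bound is enough because the snapshots are chosen by quantiles.

\paragraph{Extension to the MPMD problem.}
We use the slowed moat growing of~\cite{Ahm} to pair the requests tentatively along a forest of length $O(\OPT)$. At each multiple of $K^j$, we sweep the part of the forest that lies within time $3K^j$ of the present. Each edge is paid for in $O(\log_K n)$ sweeps. The main lemma shows that the waiting cost over \emph{all} levels is only $O(K)$ times the length of the forest.

\subsection{Other Related Work}

\paragraph{Special spaces and other delays.}
Deterministic $O(h)$ ratios are known on trees of height $h$~\cite{ACK,Ash}. For MPMD on two points, the optimal deterministic ratio is $3$~\cite{ESW}. Concave delays are studied in~\cite{ARV,DU,Ahm}, size-based and convex delays in~\cite{DU,GSU}, and noncrossing delays in~\cite{AGLSU}. We consider only linear delays.

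\paragraph{Sources of the tools.}
Rounding short distances to zero is a standard device from tree embeddings~\cite{Bar}. Our hubs play the role of the height reduction of~\cite{BBMN}, which~\cite{ACK} uses for the same purpose. Selecting a sample by a quantile of its distances to other samples comes from robust estimation; see~\cite{HS}. Lemma~\ref{lem:fresh} is a Carleson-type packing argument from harmonic analysis. The relaxation in Section~\ref{sec:tokens} is close to the task-system view of~\cite{DU}. Moat growing is due to Goemans and Williamson~\cite{GW} and was first used for MPMD in~\cite{BKLS}. Matching inside components that are built online is the plan of~\cite{DW,Ahm}.

\section{Preliminaries}

\subsection{Problem Definition}

An \emph{item} $v$ is a request or a server. It has a location $x_v$ in a space with metric $d$ and an arrival time $a_v\ge0$. On its arrival, the algorithm learns its type and its distances to the items seen so far. Matching $u$ and $v$ at a time $t\ge\max\{a_u,a_v\}$ is irrevocable and costs $d(x_u,x_v)+(t-a_u)+(t-a_v)$. Every item must be matched eventually.

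Let $X=\{\xi_1,\dots,\xi_n\}$ be the locations of the input in order of first appearance. Let $X_t$ consist of those that have appeared by time $t$. For $Y\subseteq X$, let $\delta(Y)$ be the least distance between distinct points of $Y$, or $\infty$ if $|Y|\le1$. We write $e_x$ for the unit vector at $x$, and we identify $\Z^Y$ with the vectors in $\Z^X$ that are supported on $Y$. Logarithms are binary unless a base is shown.

\subsection{Token Processes}\label{sec:tokens}

A \emph{token process} maintains a vector $q(t)\in\Z^X$, initially zero. A request at $x$ adds $e_x$ to it, and a server at $x$ subtracts $e_x$. The process may also make \emph{moves}, finitely many in any bounded time interval. A move adds $e_x-e_{x'}$ for two locations already seen and has \emph{price} $d(x,x')$. It is allowed whatever the current entries of $q$ are. The cost of the process is
\[
(\text{total price of its moves})+\int_0^\infty\|q(t)\|_1\,dt .
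\]
For MPMD we work modulo $2$, and $\|q\|_1$ is the number of nonzero entries. Appendix~\ref{app} proves the following lemma.

\begin{lemma}\label{lem:token}
A deterministic online token process of finite cost yields a deterministic online matching algorithm of no greater cost.
\end{lemma}

For a vector $b$ whose entries sum to zero, let $|b|$ be the least total price of moves that add up to $b$. By the triangle inequality, this minimum is attained by moves within the support of $b$.

\subsection{Quantiles}

For an interval $I$ and a step function $F\ge0$ on $I$, let $Q_I(F)$ be the least $\lambda$ such that $F\le\lambda$ on at least three quarters of $I$. If $\lambda<Q_I(F)$, then $F>\lambda$ on more than a quarter of $I$. In particular,
\begin{equation}\label{eq:markov}
Q_I(F)\le\frac4{|I|}\int_I F(t)\,dt .
\end{equation}

\section{The Snapshot Algorithm}

Section~\ref{sec:hubs} constructs the hubs, and Section~\ref{sec:norms} defines the transport costs used at each level $j\in\Z$. Section~\ref{sec:alg} gives the algorithm. Section~\ref{sec:props} collects two lemmas for the analysis. Ties are broken by fixed rules throughout.

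\subsection{Hubs}\label{sec:hubs}

For $Y\subseteq X$, we define sets $H_j(Y)\subseteq Y$ of hubs and assign each point of $Y$ to a hub at every level. If $2^j\le\delta(Y)$, then $H_j(Y)=Y$ and each point is its own hub.

Otherwise, scan $H_{j-1}(Y)$ in nonincreasing order of the number of points assigned to each hub at level $j-1$. Keep a hub if it is at distance at least $2^j$ from all the hubs kept so far. If it is not, reassign its points to a kept hub at distance less than $2^j$ from it. The kept hubs form $H_j(Y)$.

\begin{lemma}\label{lem:hubs}
We have $H_{j+1}(Y)\subseteq H_j(Y)$, and distinct points of $H_j(Y)$ are at distance at least $2^j$. Every $x\in Y$ satisfies
\[
d(x,H_j(Y))\le2^{j+1}\qquad\text{and}\qquad
\sum_{j\in\Z}2^{-j}d(x,H_{j+1}(Y))\le4\log n .
\]
\end{lemma}
\begin{proof}
The first two claims hold by construction. When $x$ is reassigned, its new hub was scanned before its old one. So the number of points that share a hub with $x$ at least doubles. Hence the set $L$ of levels at which $x$ is reassigned has at most $\log n$ elements. Moreover, $d(x,H_j(Y))\le\sum_{i\in L,\,i\le j}2^i\le 2^{j+1}$. Each $i\in L$ contributes at most $\sum_{j\ge i-1}2^{i-j}=4$ to the displayed sum.
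\end{proof}

\subsection{Transport Costs}\label{sec:norms}

The \emph{level-$j$ length} of a pair of locations is
\[
c_j(\xi_i,\xi_{i'})=
\begin{cases}
0,& d(\xi_i,\xi_{i'})\le 2^j/(8\max\{i,i'\}^2),\\
d(\xi_i,\xi_{i'}),&\text{otherwise.}
\end{cases}
\]
It is known as soon as both locations have appeared, and $c_{j+1}\le c_j$. For $b\in\Z^Y$, let $T_j^Y(b)$ be the least total level-$j$ length of a multiset of moves within $Y$ that adds up to $b$. It is infinite if the entries of $b$ do not sum to zero. Define
\begin{align*}
M_j^Y(b)&=\min\{T_j^Y(b-p):p\in\Z^{H_j(Y)}\},\\
N_j^Y(b)&=\min\{T_j^Y(b-p):p\in\Z^{H_{j+1}(Y)}\},\\
P_j^Y(b)&=4\min\{T_j^Y(b-p)+2^j\|p\|_1:p\in\Z^Y\}.
\end{align*}
In $M$ and $N$, units may be left at hubs for free. In $P$, they may be left anywhere for a penalty. All three functions are symmetric and subadditive, and for $Y\subseteq Y'$,
\begin{equation}\label{eq:order}
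M_j^Y\le N_j^Y\le P_j^Y,\qquad M_j^Y\le N_{j-1}^Y,\qquad P_j^{Y'}\le P_j^Y .
\end{equation}
To see that $N_j^Y\le P_j^Y$, move each penalized unit to $H_{j+1}(Y)$, which is within distance $4\cdot2^j$. The other inequalities follow directly from the definitions.

Let $\pi_j^Y(b)$ be a vector $p$ that attains $M_j^Y(b)$. We take $p=b$ whenever $b$ is already supported on $H_j(Y)$.

\subsection{Algorithm Description}\label{sec:alg}

Let $A(t)$ be the sum of $e_{x_r}$ over the requests that have arrived by time $t$, minus the corresponding sum over servers. Thus $A(t)=0$ for $t<0$.

A \emph{window of level $j$} is an interval $I=[k2^j,(k+1)2^j)$ with $k\in\Z$. Put $Y_I=X_{(k+1)2^j}$. For $\nu\in\{N_j^{Y_I},P_j^{Y_I}\}$ and $\theta\in I$, define the radius
\[
\rho_\nu(\theta)=Q_I\bigl(t\mapsto\nu(A(t)-A(\theta))\bigr).
\]
When $I$ ends, the algorithm picks $\theta\in I$ such that
\begin{equation}\label{eq:select}
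\rho_\nu(\theta)\le Q_I(\rho_\nu)\qquad\text{for both choices of }\nu .
\end{equation}
Such a time exists because each of the two conditions holds on at least three quarters of $I$. The \emph{snapshot} of $I$ is $Z_I=A(\theta)$. It is used during the next window: we set $Z_j(t)=Z_I$ for $(k+1)2^j\le t<(k+2)2^j$.

Let $\tau_j(t)$ be the last multiple of $2^{j-1}$ that is at most $t$, and define
\[
B_j(t)=Z_{j-1}(t)-Z_j(t),\qquad p_j(t)=\pi_j^{X_{\tau_j(t)}}(B_j(t)).
\]
This is well defined because both snapshots are supported on $X_{\tau_j(t)}$. The algorithm is the token process that maintains
\begin{equation}\label{eq:q}
q(t)=A(t)-\sum_{j\in\Z}\bigl(B_j(t)-p_j(t)\bigr).
\end{equation}
The entries of each term $B_j-p_j$ sum to zero. The term vanishes if $2^j\le\delta(X_t)$, and also if $2^{j-1}>t$. So the sum is finite, it can be computed from the input seen so far, and it changes finitely often in any bounded interval. There are two kinds of events, and arrivals at a given time are handled first.
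\begin{enumerate}\item \textbf{An item arrives.} The vectors $A$ and $q$ change by the same amount. No move is made.
\item \textbf{Some windows end.} Their snapshots are taken, and the affected vectors $p_j$ are recomputed. The algorithm makes the cheapest moves that restore Eq.~\eqref{eq:q}.
\end{enumerate}

\subsection{Basic Properties}\label{sec:props}

The first lemma converts level-$j$ lengths back into prices.

\begin{lemma}\label{lem:round}
Every walk from $x$ to $x'$ in $X$ has level-$j$ length at least $d(x,x')-2^j/4$. Consequently, if the entries of $b\in\Z^Y$ sum to zero, then
\begin{enumerate}
\item[(a)] $|b|\le T_j^Y(b)+2^j\|b\|_1/8$, and
\item[(b)] $|b|\le2T_{j+1}^Y(b)$ if $b$ is supported on $H_j(Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that the walk is a simple path. Each location $\xi_i$ is on at most two of its edges. So the edges of level-$j$ length zero have true length at most $\sum_{i\ge2}2\cdot2^j/(8i^2)\le2^j/4$ in total.

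By flow decomposition, a multiset of moves that adds up to $b$ contains $\|b\|_1/2$ edge-disjoint paths that pair the negative units of $b$ with the positive units. Replacing each path by a single move proves (a). In (b), the ends $x,x'$ of a path are distinct hubs. The level-$(j+1)$ length of the path is therefore at least $d(x,x')-2^j/2\ge d(x,x')/2$.
\end{proof}

Call $f:X\to[-1,1]$ \emph{$j$-smooth} if $|f(x)-f(x')|\le3\cdot2^{-j}c_j(x,x')$ for all $x,x'\in X$. A $(j+1)$-smooth function is also $j$-smooth.

\begin{lemma}\label{lem:smooth}
Every function $H_j(Y)\to[-1,1]$ extends to a $j$-smooth function on $X$. If $f$ is $j$-smooth and $b\in\Z^Y$, then
\[
|\ip fb|\le3\cdot2^{-j}T_j^Y(b)\qquad\text{and}\qquad|\ip fb|\le2^{-j}P_j^Y(b).
\]
\end{lemma}
\begin{proof}
Consider the shortest-path pseudometric of $c_j$ on $X$. By Lemma~\ref{lem:round}, distinct hubs of $H_j(Y)$ are at distance at least $\frac34 2^j$ in it. Thus the given function is $(3\cdot2^{-j})$-Lipschitz. Extend it with the same constant by McShane's formula, and truncate the result to $[-1,1]$.

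The first inequality follows by summing over the moves. For the second, take $p$ attaining $P_j^Y(b)$ and use $|\ip fb|\le3\cdot2^{-j}T_j^Y(b-p)+\|p\|_1$.
\end{proof}

\section{Analysis}

We assign an error $\eps_I$ to each window in Section~\ref{sec:acc}. Section~\ref{sec:sum} shows that the errors add up to $O(\log n)\OPT$. Sections~\ref{sec:wait} and~\ref{sec:price} bound the two parts of the cost by these errors.

Fix an optimal offline solution, with distance cost $D^*$ and delay cost $W^*$. Let $y^*(t)$ be the sum of $e_{x_r}-e_{x_s}$ over the pairs $rs$ that it has matched by time $t$, and let $w(t)$ be the number of its waiting items. Then $g(t)=A(t)-y^*(t)$ is the signed sum of the waiting items. We have $\|g(t)\|_1\le w(t)$ and $\int w=W^*$.

\subsection{The Accuracy of a Snapshot}\label{sec:acc}

For a window $I=[k2^j,(k+1)2^j)$, let
\[
I^+=[k2^j,(k+2)2^j],\qquad I'=[(k+1)2^j,(k+2)2^j].
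\]
Thus $I'$ is the closure of the period in which $Z_I$ is used. Call $I$ \emph{fresh} if some location first appears during $I^+$, and \emph{calm} otherwise. If $I$ is calm, then $X_t=Y_I$ throughout $I^+$. Let $\nu_I$ be $N_j^{Y_I}$ if $I$ is calm and $P_j^{Y_I}$ if $I$ is fresh.

For an optimal pair $rs$, put $\ell_j(rs)=4\min\{c_j(x_r,x_s),2^{j+1}\}$. This is an upper bound on both $P_j^Y$ and $N_j^Y$ at $e_{x_r}-e_{x_s}$, for every $Y$ that contains the two locations. Let $\mu_I$ be the sum of $\ell_j(rs)$ over the pairs that the optimum matches during $I^+$. Define
\[
\lambda_I=Q_I\bigl(t\mapsto\nu_I(g(t))\bigr),\qquad \eps_I=3\lambda_I+2\mu_I .
\]

\begin{lemma}\label{lem:acc}
Let $I$ be a window of level $j$, and let $\tau\in I'$. Then $N_j^{X_\tau}(Z_I-y^*(\tau))\le\eps_I$. If $I$ is fresh, then also $P_j^{X_\tau}(Z_I-y^*(\tau))\le\eps_I$.
\end{lemma}
\begin{proof}
Write $\nu=\nu_I$. Call $t\in I$ \emph{good} if $\nu(g(t))\le\lambda_I$. At least three quarters of $I$ is good. For good $t$ and $t'$, we have $\nu(A(t)-A(t'))\le2\lambda_I+\mu_I$. Hence $\rho_\nu\le2\lambda_I+\mu_I$ at every good time, and so $Q_I(\rho_\nu)\le2\lambda_I+\mu_I$.

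By Eq.~\eqref{eq:select}, the inequality $\nu(A(t)-Z_I)\le2\lambda_I+\mu_I$ holds on at least three quarters of $I$. In particular, it holds at some good time $t$. For this time,
\[
\nu(Z_I-y^*(t))\le3\lambda_I+\mu_I .
\]
If $I$ is calm, then $\nu=N_j^{X_\tau}$, and replacing $y^*(t)$ by $y^*(\tau)$ adds at most $\mu_I$. If $I$ is fresh, first pass from $P_j^{Y_I}$ to $P_j^{X_\tau}$ by Eq.~\eqref{eq:order}. Then make the same replacement, and use $N_j^{X_\tau}\le P_j^{X_\tau}$.
\end{proof}

Suppose that $I$ has level $j-1$, that $J$ has level $j$, and that $\tau\in I'\cap J'$. Subtract $y^*(\tau)$ from both snapshots. Lemma~\ref{lem:acc} and Eq.~\eqref{eq:order} then give
\begin{equation}\label{eq:M}
M_j^{X_\tau}(Z_I-Z_J)\le\eps_I+\eps_J .
\end{equation}

\subsection{Charging the Errors to the Optimal Solution}\label{sec:sum}

A single moment can lie in fresh windows at arbitrarily many levels. The next lemma shows that this does not matter for quantiles.

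\begin{lemma}\label{lem:fresh}
We have $\sum_{I\text{ fresh}}|I|\,Q_I(w)\le4(\log n+5)W^*$.
\end{lemma}
\begin{proof}
A given time lies in $I^+$ for at most three windows of each level. So in any window $J$, at most $\min\{2^i,3n\}$ of the subwindows of length $|J|/2^i$ are fresh. Therefore
\begin{equation}\label{eq:pack}
\sum_{I\subseteq J,\ I\text{ fresh}}|I|\le|J|\sum_{i\ge0}\min\{1,3n/2^i\}\le(\log n+5)|J| .
\end{equation}
Fix $\lambda\ge0$ and let $\Omega_\lambda=\{t:w(t)>\lambda\}$. Every window with $Q_I(w)>\lambda$ satisfies $|I\cap\Omega_\lambda|>|I|/4$. These windows have bounded length, so each lies in a maximal one. The maximal ones are disjoint and have total length at most $4|\Omega_\lambda|$. By Eq.~\eqref{eq:pack}, the fresh windows with $Q_I(w)>\lambda$ have total length at most $4(\log n+5)|\Omega_\lambda|$. Now integrate over $\lambda$ and use $\int_0^\infty|\Omega_\lambda|\,d\lambda=W^*$.
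\end{proof}

\begin{lemma}\label{lem:sum}
Summing over the windows of all levels, $\sum_I\eps_I\le(96\log n+240)\OPT$.
\end{lemma}
\begin{proof}
Consider an optimal pair $rs$ at distance $\ell>0$. The levels with $2^{j+1}\le\ell$ contribute at most $8\ell$ to $\sum_j\ell_j(rs)$. The levels with $2^j\ge8n^2\ell$ contribute nothing. At most $2\log n+5$ levels remain, and each contributes at most $4\ell$. The pair is counted in at most three windows per level, so
\[
\sum_I\mu_I\le12(2\log n+7)D^* .
\]
If $I$ is calm and $t\in I$, then $Y_I=X_t$. Hence $\nu_I(g(t))$ is at most the sum of $d(x_v,H_{j+1}(X_t))$ over the items $v$ that wait at time $t$. By Eq.~\eqref{eq:markov} and Lemma~\ref{lem:hubs},
\[
\sum_{I\text{ calm}}\lambda_I\le4\int\sum_{v\text{ waiting at }t}\ \sum_j2^{-j}d(x_v,H_{j+1}(X_t))\,dt\le16W^*\log n .
\]
If $I$ is fresh, then $\nu_I(g(t))\le4|I|\,w(t)$. Lemma~\ref{lem:fresh} gives $\sum_{I\text{ fresh}}\lambda_I\le16(\log n+5)W^*$. The three bounds and $\OPT=D^*+W^*$ prove the lemma.
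\end{proof}

\subsection{Bounding the Waiting Cost}\label{sec:wait}

\begin{lemma}\label{lem:wait}
We have $\int_0^\infty\|q(t)\|_1\,dt\le W^*+11\sum_I\eps_I$.
\end{lemma}
\begin{proof}
Fix $t\ge0$ and omit it from the notation. Let $\eps_j$ be the error of the window whose snapshot is $Z_j$, and let $E_j=Z_j-y^*$. Choose $j_0<j_1$ such that $2^{j_0}\le\delta(X)$, $2^{j_1}>t$, and $c_{j_1}$ is identically zero. Then $Z_{j_1}=0$, and Eq.~\eqref{eq:q} becomes
\[
q=g-E_{j_0}+\sum_{j_0<j\le j_1}p_j .
\]
Let $\sigma:X\to\{-1,0,1\}$ be the sign of $q$. The function $f_{j_0}=\sigma$ is $j_0$-smooth. For $j_0<j\le j_1$, Lemma~\ref{lem:smooth} gives a $j$-smooth function $f_j$ that agrees with $\sigma$ on $H_j(X_{\tau_j(t)})$. Thus $\ip\sigma{p_j}=\ip{f_j}{p_j}$. Since $B_j=E_{j-1}-E_j$, summation by parts yields
\[
\|q\|_1=\ip\sigma g+\sum_{j_0<j\le j_1}\ip{f_j}{p_j-B_j}
+\sum_{j_0\le j<j_1}\ip{f_{j+1}-f_j}{E_j}-\ip{f_{j_1}}{E_{j_1}} .
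\]
The first term is at most $w(t)$. The last term is zero, because $f_{j_1}$ is constant and the entries of $E_{j_1}=-y^*$ sum to zero. Lemma~\ref{lem:smooth} and Eq.~\eqref{eq:M}, with $\tau=\tau_j(t)$, give
\[
\ip{f_j}{p_j-B_j}\le3\cdot2^{-j}(\eps_{j-1}+\eps_j).
\]
For $\ip{f_{j+1}-f_j}{E_j}$, consider the window of $Z_j$.
\begin{itemize}
\item \textbf{Case 1: the window is calm.} Then $X_{\tau_j(t)}=X_{\tau_{j+1}(t)}=X_t$. Both functions agree with $\sigma$ on $H_{j+1}(X_t)$, so their difference vanishes there. We may therefore subtract from $E_j$ a vector that attains $N_j^{X_t}(E_j)$. By Lemmas~\ref{lem:smooth} and~\ref{lem:acc}, the term is at most $6\cdot2^{-j}\eps_j$.
\item \textbf{Case 2: the window is fresh.} By the same lemmas, the term is at most $2\cdot2^{-j}P_j^{X_t}(E_j)\le2\cdot2^{-j}\eps_j$.
\end{itemize}
Altogether, $\|q(t)\|_1\le w(t)+11\sum_j2^{-j}\eps_j$. Each snapshot of level $j$ is used for time $2^j$, so integration over $t$ completes the proof.
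\end{proof}

\subsection{Bounding the Price of the Moves}\label{sec:price}

\begin{lemma}\label{lem:price}
The total price of the moves is at most $60\sum_I\eps_I$.
\end{lemma}
\begin{proof}
No move is made at time $0$. Fix a time $t>0$ at which windows end, let $2^i$ be the largest power of two of which $t$ is a multiple, and put $Y=X_t$. We pass from the old value of the sum in Eq.~\eqref{eq:q} to the new value in steps, and we bound the price of each step. Steps that affect only levels with $2^j\le\delta(X)$ change nothing and are omitted. Every window $I$ that occurs below satisfies $t\in I'$.

\emph{Updating the hubs.} For each $j\le i+1$, keep the old snapshots but replace $Y'=X_{t-2^{j-1}}$ by $Y$ in the definition of $p_j$. This is free if $Y'=Y$. Otherwise, a location first appeared in $(t-2^{j-1},t]$. The old windows $I$ and $J$ of levels $j-1$ and $j$ are then both fresh.

Write $B=Z_I-Z_J$ and $\eta=\eps_I+\eps_J$, and let $p'=\pi_j^{Y'}(B)$ and $p=\pi_j^Y(B)$. Eq.~\eqref{eq:M}, applied at times $t-2^{j-1}$ and $t$, gives $T_j^{Y'}(B-p')\le\eta$ and $T_j^Y(B-p)\le\eta$. So $T_j^Y(p-p')\le2\eta$. Let $f$ be a $j$-smooth extension of the sign of $p$ from $H_j(Y)$. Lemmas~\ref{lem:smooth} and~\ref{lem:acc} give
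\begin{align*}
\|p\|_1&=\ip f{p-B}+\ip f{Z_I-y^*(t)}-\ip f{Z_J-y^*(t)}\\
&\le3\cdot2^{-j}\eta+2^{1-j}\eps_I+2^{-j}\eps_J\le5\cdot2^{-j}\eta .
\end{align*}
The same bound holds for $p'$. By Lemma~\ref{lem:round}(a), the step has price $|p-p'|\le4\eta$.

\emph{Updating the snapshots.} Now replace the old $Z_j$ by the new one for each $j\le i$, one level at a time. This affects only the terms $j$ and $j+1$ of Eq.~\eqref{eq:q}, and both now use the set $Y$. The sum $B_j+B_{j+1}$ does not change, so the resulting change $b$ in $q$ is supported on $H_j(Y)$.

The vector $b$ is a signed sum of the old and new values of $B_j-p_j$ and $B_{j+1}-p_{j+1}$. Four windows are involved: the old and new windows of level $j$, and one window of each adjacent level. Let $\eta$ be the sum of their errors. Four applications of Eq.~\eqref{eq:M} give $T_{j+1}^Y(b)\le2\eta$. By Lemma~\ref{lem:round}(b), the step has price at most $4\eta$.

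Finally, a window $I$ of level $j$ is involved only at the three multiples of $2^{j-1}$ in $I'$. At each of them, it takes part in at most two hub updates and three snapshot updates. It is charged $4\eps_I$ each time, and hence at most $60\eps_I$ in total.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

By Lemmas~\ref{lem:sum}, \ref{lem:wait}, and~\ref{lem:price}, the token process costs at most
\[
W^*+71\sum_I\eps_I\le\bigl[1+71(96\log n+240)\bigr]\OPT .
\]
Lemma~\ref{lem:token} turns it into a matching algorithm with the same guarantee. Eq.~\eqref{eq:q} refers only to arrivals and distances that have already been revealed. This proves the theorem.\qed

\section{Extension to Non-Bipartite Matching with Delays}

We now prove Theorem~\ref{thm:nb}. Section~\ref{sec:pair} forms tentative pairs along a short forest. Section~\ref{sec:sweep} describes a token process on that forest, and Sections~\ref{sec:nbprice} and~\ref{sec:nbwait} bound its cost.

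Let $D(u,v)=d(x_u,x_v)+|a_u-a_v|$. Matching $u$ and $v$ costs at least $D(u,v)$, so the minimum $D$-length of a perfect matching is at most $\OPT$. Two requests with the same location and arrival time are matched at once. By the triangle inequality, removing them does not increase this minimum. We may thus assume that $D(u,v)>0$ for distinct requests.

\subsection{Pairing the Requests}\label{sec:pair}

We run the moat-growing process of~\cite{Ahm} at rate $1/2$. The arrived requests are partitioned into \emph{clusters}, and each new request starts as a singleton. Each current cluster $S$ of odd size raises a variable $y_S$ at rate $1/2$. The \emph{load} of $uv$ is the sum of $y_S$ over the sets $S$ that contain exactly one of $u$ and $v$.

When two arrived requests in different clusters have load $D(u,v)$, their clusters merge and $uv$ becomes a \emph{merge edge}. The merge edges form a forest. Each odd cluster has one unpaired request, and each even cluster has none. When two odd clusters merge, their unpaired requests form a \emph{pair}. Pairs are not yet matched. Let $F$ be the union of the forest paths between paired requests.

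\begin{lemma}\label{lem:forest}
Every request is paired, strictly after its arrival. The total time that requests spend unpaired is at most $2\OPT$, and $D(F)\le4\OPT$.
\end{lemma}
\begin{proof}
When the later of $u$ and $v$ arrives, their load is at most $|a_u-a_v|/2<D(u,v)$. So no request merges on arrival, and no load ever exceeds $D(u,v)$. After the last arrival, odd clusters keep growing until none is left.

Let $\Lambda$ be the final value of $\sum_Sy_S$. Every perfect matching has an edge that leaves each odd set, so $\Lambda\le\OPT$. Let $o(t)$ be the number of odd clusters. The total unpaired time is $\int o(t)\,dt=2\Lambda$.

For $D(F)$ we adapt the degree argument of~\cite{GW}. Fix a time $t$. Contract the current clusters in $F$, and delete the edges between two future requests. Give each of the $f(t)$ edges from an arrived request to a future request its own leaf. The result is a forest.

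No even cluster has degree one in this forest. Indeed, an edge that leaves it lies on the path of a later pair, and both ends of that path are outside the cluster. Degrees in a forest average at most two, so the odd clusters have total degree at most $2o(t)+f(t)$. Each edge of $F$ has final load equal to its $D$-length, and $\int f(t)\,dt\le D(F)$. Therefore
\[
D(F)\le\tfrac12\int\bigl(2o(t)+f(t)\bigr)\,dt\le2\Lambda+\tfrac12D(F).\qedhere
\]
\end{proof}

We draw this forest with a continuous \emph{height} $h$. A request $v$ is a vertex of height $a_v$. An edge $e=uv$ of $F$ is a curve that descends from $u$ to height $\min\{a_u,a_v\}-d(e)$ and then ascends to $v$, where $d(e)=d(x_u,x_v)$.

When a pair $uv$ forms at time $t$, we add vertices $u'$ and $v'$ of height $t$ at the locations of $u$ and $v$. We join them to $u$ and $v$ by monotone edges, for which $d(e)=0$. The path from $u'$ to $v'$ is the \emph{route} of the pair. The union of all routes is still a forest. Every edge spans a positive range of heights, and this range is at least $d(e)$.

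\subsection{The Sweep Process}\label{sec:sweep}

Fix an integer $K\ge2$ and any subsequence $\Gamma_1,\Gamma_2,\dots$ of the routes, formed at times $t_1\le t_2\le\cdots$. Let $G_k$ be the union of the first $k$ of them, and let $G$ be the union of all of them. Let $n'$ be the number of locations in $G$, and let $V$ be the total variation of $h$ over $G$. By Lemma~\ref{lem:forest},
\begin{equation}\label{eq:V}
2\sum_{e\in G}d(e)\le V\le2D(F)+2\OPT\le10\OPT .
\end{equation}
Order the vertices by height, breaking ties in a fixed way. The \emph{top} of a set is its last vertex in this order. The process keeps tokens on vertices and has two kinds of events.
\begin{enumerate}
\item \textbf{A route is added.} A token is placed on each of its two ends.
\item \textbf{A sweep of level $j\in\Z$ occurs.} This happens at every positive multiple $t$ of $K^j$. The \emph{region} of the sweep consists of the points of the current forest with height at least $t-3K^j$. A component of the region is \emph{processed} if its top has height at least $t-2K^j$. The tokens of each processed component are removed. If their number was odd, one token is placed on its top.
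\end{enumerate}
At a given time, routes are added first, and the sweeps follow in increasing order of level. A sweep whose region contains no whole edge changes nothing, so all sufficiently low levels can be skipped.

Each vertex holds at most one token, and each component of the current forest holds an even number. After the last route, a sweep of sufficiently high level removes all tokens. The vector $q$ records the parity of the number of tokens at each location, and each change is carried out by the cheapest moves modulo $2$.

\subsection{Bounding the Price of the Sweeps}\label{sec:nbprice}

\begin{lemma}\label{lem:nbprice}
The sweeps have total price at most $\bigl(8K+2+2\log_K(3n')\bigr)V$.
\end{lemma}
\begin{proof}
Suppose that a level-$j$ sweep at time $t$ processes a component $C$ that holds tokens. We first show that $C$ spans a range of heights of length at least $K^{j-1}$.

Otherwise, $C$ does not reach height $t-3K^j$, so it is a whole component of the current forest. Its top has height $t_k$, where $\Gamma_k$ is the last route in $C$. The first level-$(j-1)$ sweep after the addition of $\Gamma_k$ occurs before time $t_k+K^{j-1}$, and it precedes the present sweep. That sweep processed all of $C$ and removed its tokens, a contradiction.

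Each point of $G$ lies in the regions of at most four sweeps of level $j$. Hence these sweeps process at most $4V/K^{j-1}$ components with tokens in total.

Since $C$ is a tree, the change in its tokens can be carried out by moves along its edges, with each edge used at most once. Fix a minimum spanning tree $\mathcal T$ of the $n'$ locations. Replace each used edge with $d(e)\le K^j/n'$ by the path in $\mathcal T$ between its locations. All edges of that path have length at most $d(e)$. After cancellation modulo $2$, the price for $C$ is at most
\[
\sum_{e\subseteq C:\ d(e)>K^j/n'}d(e)\ +\sum_{f\in\mathcal T:\ d(f)\le K^j/n'}d(f).
\]
An edge $e$ occurs in the first sum only if $d(e)/3\le K^j<n'd(e)$. This allows at most $1+\log_K(3n')$ levels and four sweeps per level. By Eq.~\eqref{eq:V}, the first sums total at most $2(1+\log_K(3n'))V$. The second sums total at most
\[
4KV\sum_{f\in\mathcal T}d(f)\sum_{j:\ K^j\ge n'd(f)}K^{-j}\le4KV\cdot n'\cdot\frac2{n'}=8KV .\qedhere
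\]
\end{proof}

\subsection{Bounding the Waiting Time of the Tokens}\label{sec:nbwait}

Call a height $\tau$ \emph{generic} if it is not the height of a vertex or of the lowest point of an edge. Let $\kappa(\tau)$ be the number of points of $G$ at a generic height $\tau$. Then $\int\kappa(\tau)\,d\tau=V$.

An edge of $\Gamma_k$ is \emph{new} if it is not in $G_{k-1}$. Let $\beta_k$ be $t_k$ minus the least height of a point on a new edge of $\Gamma_k$. A new edge may lie far in the past, but the next lemma limits this effect.

\begin{lemma}\label{lem:depth}
We have $\sum_k\beta_k\le V$.
\end{lemma}
\begin{proof}
Let $\tau\in(t_k-\beta_k,t_k)$ be generic. The part of $\Gamma_k$ between its first and last points at height $\tau$ contains a piece of a new edge. Since $G$ is a forest, these two points are connected in $G_k$ but not in $G_{k-1}$. Each such $k$ thus merges two classes in a partition of the $\kappa(\tau)$ points at height $\tau$. So there are at most $\kappa(\tau)$ such indices $k$. Integrate over $\tau$.
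\end{proof}

\begin{lemma}\label{lem:nbwait}
The total waiting time of the tokens is at most $12KV$.
\end{lemma}
\begin{proof}
For each vertex $z$ that holds a token for a positive time, let $h(z)+\omega_z$ be the supremum of the times at which it does so. The total waiting time is at most $\sum_z\omega_z$. Choose $j$ with $2K^j<\omega_z\le2K^{j+1}$, and put $\delta_z=K^j$. It suffices to prove that $\sum_z\delta_z\le6V$.

\emph{A sweep for each vertex.} We claim that some sweep of a level $i\ge j$, at a time $t_z>h(z)+\delta_z$, processes a component $C$ with top $z$ and leaves a token on $z$. Consider the level-$j$ sweep whose time lies in $(h(z)+K^j,h(z)+2K^j]$. It processes the component of $z$. If $z$ holds a token right after it, the claim holds. Otherwise, $z$ receives a token in a later sweep. The level $i$ of that sweep satisfies $2K^i>K^j$, so $i\ge j$.

The component $C$ held an odd number of tokens, so it is not a whole component of the forest. Hence it reaches height $t_z-3K^i\le h(z)-\delta_z$. Let $k_z$ be the number of routes present at this sweep.

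Fix a generic $\tau$, and let $\mathcal Z(\tau)$ be the set of vertices $z$ with $h(z)-\delta_z<\tau<h(z)$. For $z\in\mathcal Z(\tau)$, let $U_z$ be the component of $z$ in $G_{k_z}\cap\{h\ge\tau\}$. Since $U_z\subseteq C$, its top is $z$. Its set $S_z$ of points at height $\tau$ is nonempty.

As routes are added, components only grow and merge. So the sets $S_z$ form a laminar family, and at most $2\kappa(\tau)$ of them are distinct. For each distinct set $S$, list the vertices with $S_z=S$ in order of $k_z$. It remains to count consecutive vertices $z,z'$ in these lists.

\emph{Charging a repetition to a route.} For such $z$ and $z'$, we have $U_z\subsetneq U_{z'}$, because their tops differ. Let $k\in(k_z,k_{z'}]$ be the first index at which the component of $z$ above $\tau$ grows, and let $U$ be the enlarged component. Since $U_z\subseteq U\subseteq U_{z'}$, the set of points of $U$ at height $\tau$ is $S$.

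Some vertex $u\in U_z$ is incident to a new edge of $\Gamma_k$. Let $\Gamma\subseteq U$ be the maximal subpath of $\Gamma_k$ in $\{h\ge\tau\}$ that contains $u$. It contains a piece of that new edge. If both ends of $\Gamma$ had height $\tau$, they would belong to $S$ and would already be connected in $G_{k-1}$. This is impossible in a forest. So $U$ contains an end $v$ of the route $\Gamma_k$.

We charge the repetition to $(k,v)$. This pair determines $U$, and hence $S$. It then determines $z$, which is the last vertex in the list of $S$ with $k_z<k$. So no pair $(k,v)$ is charged twice at height $\tau$.

Furthermore, $\beta_k\ge t_k-h(u)\ge t_k-h(z)$, and $t_k-h(z)\ge t_z-h(z)>\delta_z>h(z)-\tau$. Hence $t_k-2\beta_k<\tau<t_k$. Each route has two ends, so
\[
|\mathcal Z(\tau)|\le2\kappa(\tau)+2\,\bigl|\{k:t_k-2\beta_k<\tau<t_k\}\bigr| .
\]
Integration over $\tau$ and Lemma~\ref{lem:depth} give $\sum_z\delta_z\le2V+4\sum_k\beta_k\le6V$.
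\end{proof}

\subsection{Proof of Theorem~\ref{thm:nb}}

By Eq.~\eqref{eq:V} and Lemmas~\ref{lem:nbprice} and~\ref{lem:nbwait}, one sweep process costs $O(K+\log n'/\log K)\OPT$. Since $n$ is unknown, we run a separate process for each parameter $K_i=2^{2^i}$ with $i\ge0$. A route formed at time $t$ is given to the process with the least $i$ such that $\log|X_t|\le K_i^3$.

The overall vector $q$ counts, modulo $2$, the unpaired requests and the tokens of all processes. Forming a pair does not change $q$. By Lemma~\ref{lem:forest}, the unpaired requests contribute at most $2\OPT$ to the cost.

Let $L=\log n$, and let $r$ be the least index with $L\le K_r^3$. If $r=0$, the ratio is $O(1)$. Otherwise, $K_{r-1}^3<L$. A process $i<r$ has $\log n'\le K_i^3$, so its ratio is $O(K_i^3/\log K_i)$. These quantities at least double with $i$, so their sum is
\[
O(K_{r-1}^3/\log K_{r-1})=O(L/\log L).
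\]
For process $r$, we have $L^{1/3}\le K_r=K_{r-1}^2<L^{2/3}$, so its ratio is also $O(L/\log L)$. Lemma~\ref{lem:token} completes the proof.\qed

\section{Concluding Remarks}

Both algorithms separate the distance cost of the optimum from its delay cost. A distance matters at only $O(\log n)$ binary scales once short distances are contracted. A delay is visible at all scales, and each algorithm avoids paying for it repeatedly. The snapshot algorithm does so by cancellation at hubs, and the sweep process does so by carrying tokens forward along the forest. We have not optimized constants or running times.

For MBPMD, a gap remains between Theorem~\ref{thm:main} and the $\Omega(\sqrt{\log n/\log\log n})$ lower bound of~\cite{Ash}. The sweep process does not close it. With signed tokens, a component may be left with many tokens of one sign, and an edge of the forest may have to carry many units.

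\section*{AI Usage and Methodology}

This paper and its proofs were produced by an AI model, Claude (Anthropic). The proofs have not been checked by a human referee or by a proof assistant.

\appendix
\section{Validity of the Token Relaxation}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:token}]
Represent $q$ by $\|q\|_1$ tokens, which carry signs in the bipartite case. Requests are positive and servers are negative. We maintain a collection of walks, called \emph{strings}. Every token and every unmatched item is an end of exactly one string. A string joins either an item to a token of the same sign, or two tokens of opposite signs. Modulo $2$, signs are ignored.

An arrival creates a token and joins it to the new item by a string of length zero. A move creates two tokens and joins them by a string whose length is the price of the move. Whenever two tokens at one location cancel, we remove them and concatenate their strings. If they were the two ends of one string, we discard it.

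A concatenation either satisfies the sign rule or has two items as its ends. In the latter case the items have opposite signs, so we match them and discard the string. Their distance is at most the length of the string. Each move belongs to at most one discarded string, so the distance cost is at most the total price.

Every unmatched item is joined to its own token, so at most $\|q(t)\|_1$ items wait at time $t$. This bounds the delay cost. Since $\int\|q(t)\|_1\,dt$ is finite, $q$ is zero at some time after the last arrival. At that time all items are matched.
\end{proof}

\end{document}
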